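# Polynomial-size hitting sets for noncommutative rank over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in deterministic polynomial time, a list of tuples of integer matrices such that every full linear pencil of a given size, over any field, is invertible at some tuple in the list. This solves the black-box problem posed by Garg, Gurvits, Oliveira and Wigderson. In every characteristic, it yields polynomial-time black-box testing of noncommutative rational identities, and explicit polynomial-size separating sets for matrix invariants and semi-invariants.

## 1. Introduction

A *pencil* over a field $F$ is a matrix $A=A_1x_1+\dots+A_nx_n$, where $A_i\in M_N(F)$ and the $x_i$ do not commute. Its *inner rank* $\rho(A)$ is the least $r$ such that $A$ is a product of an $N\times r$ and an $r\times N$ matrix over $F\langle x_1,\dots,x_n\rangle$. It is *full* if $\rho(A)=N$.

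For a tuple $T$ of $m\times m$ matrices, put $A(T)=\sum_i A_i\otimes T_i$. Substituting $T$ into a factorization gives
$$\operatorname{rank}A(T)\le m\,\rho(A).\tag{1}$$

A *hitting set* is a list of tuples, depending only on $n$ and $N$, such that every full pencil is invertible at one of them. Garg, Gurvits, Oliveira and Wigderson [GGOW] asked for a deterministic polynomial-time construction. The source paper, by Hoffmann, Mai and Speicher [HMS], computes $\rho(A)$ from the coefficients of $A$ and does not consider this problem.

### Previous results

All attributions are from memory.

* When the coefficients are given, $\rho(A)$ is computable in polynomial time ([GGOW], [IQS], Hamada–Hirai).
* The dimension bound of Derksen and Makam [DM1] implies that polynomial-size hitting sets exist. It does not construct them.
* Explicit hitting sets of **quasipolynomial** size were known for special classes:
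  * noncommutative branching programs [FS1];
  * rational formulas over $\mathbb Q$ [ACM];
  * pencils with rank-one coefficients (Gurjar–Thierauf) or rank-two skew-symmetric coefficients (Gurjar–Oki–Raj).
* For simultaneous conjugation, explicit separating invariants and Noether normalization were known in **quasipolynomial** size, in characteristic zero or large characteristic [Mul, FS2].

I also recall a 2026 preprint of Chatterjee, Ghosh, Gurjar, Raj and Thierauf that puts bipartite matching and noncommutative rank in NC using subspace designs. Less reliably, I recall 2026 announcements of polynomial-size hitting sets for noncommutative formulas, including rational ones, in characteristic zero. These recollections suggested the use of Wronskians, and I claim no priority for those statements. I know of no earlier polynomial-size hitting set for all pencils, over any field.

### New results

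**Theorem 1.** Given $n$ and $N$, one can compute in deterministic time $\operatorname{poly}(n,N)$ a list $\mathcal H(n,N)$ of $n$-tuples of square integer matrices with the following property. For every field $F$ and every pencil $A$ over $F$ in $n$ variables and of size at most $N$, some $T\in\mathcal H(n,N)$, of size $m$ say, satisfies
$$\operatorname{rank}_F A(T)=m\,\rho(A).$$
If only characteristic zero is required, all the matrices can be taken of size $nN^2$.

The core of the proof is a rank formula whose error is independent of both the dimension and the coefficients.

**Theorem 2.** Let $K$ be a field and let $q\in K^\times$ not be a root of unity. Let $a_1,\dots,a_n\in K^\times$ satisfy $a_i/a_j\notin q^{\mathbb Z}$ for $i\ne j$. Define the Hankel matrices
$$H_i^{(d)}=\left(\frac{a_i^{\,j+k+1}}{1-q^{\,j+k+1}}\right)_{0\le j,k<d}.$$
Then for every $d\ge1$ and every pencil $A$ over $K$ of inner rank $r$,
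$$dr-(n-1)r^2\le\operatorname{rank}A(H^{(d)})\le dr.$$

In the two corollaries the characteristic is arbitrary and fixed.

**Corollary 3.** One can compute in time $\operatorname{poly}(n,s)$ a list $\mathcal R(n,s)$ of matrix tuples over the prime field of $F$ with the following property. Every rational formula over $F$ in $n$ variables, with at most $s$ nodes, that defines a nonzero element of the free skew field is defined and invertible at some tuple in the list. The same holds for nonzero polynomials computed by noncommutative branching programs with at most $s$ vertices.

**Corollary 4.** Let $F$ be algebraically closed. Let $GL_N$ act on $M_N(F)^n$ by simultaneous conjugation, or let $SL_N\times SL_N$ act by left and right multiplication. In either case one can construct, in time $\operatorname{poly}(n,N)$, branching programs for homogeneous invariants that separate any two points separated by some invariant. The invariant ring is a finite module over the subalgebra they generate.

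### Comparison with the source

The key idea of [HMS] is to replace the variables by one concrete tuple, independent of $A$, whose normalized kernel dimension determines $\rho(A)$. That quantity is discrete, so it suffices to approximate it with an a priori error bound. Our argument has analogous steps, with a finite-dimensional tuple.

| Step | In [HMS] | Here |
|---|---|---|
| Universal tuple | Free semicircular operators | Moment matrices $H_i^{(d)}$ |
| Access to the kernel | Matrix Cauchy transform solving a quadratic equation | Matrix Cauchy transform solving a difference equation |
| Error bound | Lower bound on a Fuglede–Kadison determinant | Lower bound on the degree of a determinant |
| Rounding | Atoms have mass in $\frac1N\mathbb Z$ | Ranks over a division algebra lie in $d\mathbb Z$ |

To compare the two, take selfadjoint complex $A_i$ and let $\mu_S$ be the distribution of the semicircular element $S=\sum A_i\otimes s_i$. The formula $\rho(A)=N(1-\mu_S(\{0\}))$ used in [HMS], together with Theorem 2, gives
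$$0\le\frac{\dim\ker A(H^{(d)})}{Nd}-\mu_S(\{0\})\le\frac{(n-1)N}{d}.$$
So our kernel dimension plays the role of their function $\theta_S(y)$. Their certificate needs an exponentially small $y$, whereas a polynomially large $d$ suffices here.

## 2. Preliminaries

For a subspace $U\subseteq F^N$, write $A[U]=\sum_iA_iU$. We use two standard results.

**(F1)** [Cohn] The inner rank of a matrix over the free algebra equals its rank over the free skew field. In particular, a matrix of inner rank $r\ge1$ has a full $r\times r$ submatrix.

**(F2)** [Cohn, FR] A pencil is full if and only if $\dim A[U]\ge\dim U$ for every subspace $U$.

**Lemma 5.** If $q$ is an indeterminate, a pencil over $F$ has the same inner rank over $F(q)$.

*Proof.* The inner rank cannot increase. By (F1), it suffices to show that a full pencil stays full.

Let $U\subseteq F(q)^N$ and $V=A[U]$, and let $O$ be the discrete valuation ring $F[q]_{(q)}$. The modules $U\cap O^N$ and $V\cap O^N$ are direct summands of $O^N$. Their reductions $\bar U,\bar V\subseteq F^N$ therefore have dimensions $\dim U$ and $\dim V$. Since $A[\bar U]\subseteq\bar V$, (F2) over $F$ gives $\dim V\ge\dim U$. Now apply (F2) over $F(q)$. ∎

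## 3. Proof of Theorem 2

We work in the field $K((z^{-1}))$, which contains $K(z)$. The *degree* of a nonzero series is its largest exponent. For a rational function, this is the degree of the numerator minus that of the denominator.

Let $\sigma$ be the automorphism $(\sigma\phi)(z)=\phi(z/q)$. Its fixed field is $K$, because $q$ is not a root of unity. Put
$$\gamma_i(z)=\sum_{m\ge1}\frac{a_i^m}{1-q^m}\,z^{-m}.$$
For $0<q<1$ and $a_i>0$, this is the Cauchy transform of the measure $\sum_{l\ge0}a_iq^l\delta_{a_iq^l}$, whose moment matrix is $H_i^{(d)}$. Over any $K$, comparing coefficients and then telescoping gives
$$\gamma_i-\sigma\gamma_i=\frac{a_i}{z-a_i},\qquad
\gamma_i-\sigma^k\gamma_i=\sum_{l=0}^{k-1}\frac{a_iq^l}{z-a_iq^l}.\tag{2}$$
By hypothesis, the points $a_iq^l$, for $1\le i\le n$ and $l\in\mathbb Z$, are pairwise distinct.

The next two lemmas are standard arguments of difference algebra.

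**Lemma 6.** The series $1,\gamma_1,\dots,\gamma_n$ are linearly independent over $K(z)$.

*Proof.* Suppose $b=\sum_i c_i\gamma_i$ lies in $K(z)$, with $c_i\in K(z)$ not all zero. Choose such a relation with the fewest nonzero $c_i$, scaled so that some $c_h=1$. By (2),
$$b-\sigma b=\sum_i(c_i-\sigma c_i)\gamma_i+\sum_i(\sigma c_i)\frac{a_i}{z-a_i}.$$
The first sum is therefore rational, and it has fewer nonzero coefficients. By minimality $c_i=\sigma c_i$, so $c_i\in K$ for all $i$. Hence
$$b-\sigma b=\sum_i\frac{c_ia_i}{z-a_i}.$$

The right side has exactly one pole in the set $a_hq^{\mathbb Z}$. If $b$ has no pole in that set, neither does the left side. Otherwise, let $l_0$ and $l_1$ be the least and greatest $l$ for which $a_hq^l$ is a pole of $b$. Then the left side has poles at both $a_hq^{l_0}$ and $a_hq^{l_1+1}$. Either case is a contradiction. ∎

**Lemma 7.** If $\phi_1,\dots,\phi_s$ are nonzero series with distinct degrees $m_1,\dots,m_s$, then $\det(\sigma^k\phi_j)_{1\le j\le s,\ 0\le k<s}$ is nonzero and has degree $\sum_jm_j$.

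*Proof.* No larger exponent can occur. The coefficient of $z^{\sum m_j}$ is the product of the leading coefficients of the $\phi_j$ and the Vandermonde determinant of the distinct elements $q^{-m_j}$. ∎

The main estimate bounds the degree of one determinant from both sides. Such counting is classical in Padé approximation (Mahler, Shidlovsky), and it also underlies the subspace designs of Guruswami and Kopparty.

Given a pencil $A$ of size $N$ over $K$, put
$$M_m=\sum_i\frac{a_i^m}{1-q^m}A_i .$$

**Proposition 8.** Let $d,e\ge1$. Suppose $f_0,\dots,f_{d-1}\in K^N$ are not all zero and
$$\sum_{k=0}^{d-1}M_{j+k+1}f_k=0\qquad(0\le j<e).\tag{3}$$
Let $U=\operatorname{span}(f_0,\dots,f_{d-1})$ and $V=A[U]$, with dimensions $u$ and $v$. Then
$$ve<ud+(n-1)uv.$$

*Proof.* The claim is clear if $v=0$, so assume $v\ge1$. Choose bases of $U$ and $V$, and regard each $A_i$ as a $v\times u$ matrix.

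**Step 1: the Cauchy transform.** Put
$$f=\sum_kf_kz^k\in K[z]^u,\qquad G=\sum_i\gamma_iA_i=\sum_{m\ge1}M_mz^{-m}.$$
Write $Gf=g+R$, where $g\in K[z]^v$ and $R$ contains only negative powers of $z$. The coefficient of $z^{-j-1}$ in $Gf$ is the left side of (3). Hence every component of $R$ has degree at most $-e-1$.

The $u$ components of $f$ are linearly independent over $K$, because the $f_k$ span $U$.

The $v$ components of $R$ are also linearly independent over $K$. Indeed, suppose $\lambda R=0$ for a constant row vector $\lambda$. Then $\sum_i(\lambda A_if)\gamma_i=\lambda g$, so Lemma 6 gives $\lambda A_if=0$ for every $i$. Thus $\lambda$ annihilates all the vectors $A_if_k$. These span $V$, so $\lambda=0$.

Put $s=u+v$ and define the $s\times s$ determinant
$$W=\det\begin{pmatrix}f&\sigma f&\cdots&\sigma^{s-1}f\\ R&\sigma R&\cdots&\sigma^{s-1}R\end{pmatrix}.$$

**Step 2: $W$ is nonzero and has small degree.** By Gaussian elimination over $K$, we can replace the components of $f$ by polynomials with distinct degrees in $[0,d-1]$. Likewise, we can replace those of $R$ by series with distinct degrees at most $-e-1$. These row operations multiply $W$ by a nonzero constant. Lemma 7 gives $W\ne0$ and
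$$\deg W\le\sum_{j=1}^u(d-j)-\sum_{j=1}^v(e+j)
=ud-ve-\frac{u^2+v^2+u+v}{2}<ud-ve-uv.\tag{4}$$

**Step 3: $W$ is rational and has few poles.** Return to the original matrix defining $W$. For $h\in\{0,s-1\}$, multiply it on the left by
$$\begin{pmatrix}I_u&0\\-\sigma^hG&I_v\end{pmatrix}.$$
The resulting matrix $Q_h$ still has determinant $W$. Its column $k$, for $0\le k<s$, is
$$\begin{pmatrix}\sigma^kf\\(\sigma^kG-\sigma^hG)\,\sigma^kf-\sigma^kg\end{pmatrix}.$$
By (2), the entries of $Q_h$ are rational functions. Their finite poles are simple and lie among the points $a_iq^l$ with $0\le l\le s-2$. In particular, $W\in K(z)$.

If a matrix has at most a simple pole at a point, the pole order of its determinant there is at most the rank of the residue matrix. To see this, use constant row operations to put the residue in echelon form.

At the point $a_iq^l$, formula (2) shows the following.

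* Only the columns $k>l$ of $Q_0$ can have a pole. There are $s-1-l$ of them.
* Only the columns $k\le l$ of $Q_{s-1}$ can have a pole. There are $l+1$ of them.
* Every column of either residue lies in $0\oplus A_iU$, which has dimension at most $\min(u,v)$.

So the pole order of $W$ at $a_iq^l$ is at most $\min(l+1,\ s-1-l,\ u,\ v)$. This is the number of integer pairs $(\alpha,\beta)$ with $0\le\alpha<u$, $0\le\beta<v$ and $\alpha+\beta=l$. Its sum over $l$ is $uv$.

Thus $W$ has at most $nuv$ finite poles, counted with multiplicity. Since $W\ne0$,
$$\deg W\ge-nuv.\tag{5}$$
Comparing (4) and (5) proves the proposition. ∎

*Proof of Theorem 2.* The upper bound is (1). For the lower bound we may assume $r\ge1$. By (F1) we may pass to a submatrix and assume that $A$ is full of size $r$.

Put $e=d+(n-1)r$, and suppose (3) has a nonzero solution. By (F2), $1\le u\le v\le r$. Proposition 8 then gives
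$$e<\frac uv\,d+(n-1)u\le d+(n-1)r=e,$$
a contradiction. So the block matrix $(M_{j+k+1})_{0\le j<e,\ 0\le k<d}$ has full column rank $dr$.

Delete its last $(n-1)r$ block rows, which contain $(n-1)r^2$ rows. What remains is $A(H^{(d)})$, up to permutations of rows and columns. Its rank is therefore at least $dr-(n-1)r^2$. ∎

## 4. Rounding, and proof of Theorem 1

For $d\ge nN^2$, the error in Theorem 2 is less than $d$. We remove it by deforming the tuple into a division algebra, where all ranks are multiples of $d$. This use of division algebras comes from the regularity lemma of [IQS], and [ACM] also uses them for hitting sets. The deformation below does not depend on $A$.

**Proposition 9.** Let $d\ge nN^2$ and $D_d=(4d^3N)^4$. One can compute in time $\operatorname{poly}(d)$ a tuple $T^{(d)}(t)\in M_d(\mathbb Z[t])^n$ with the following property. If $d\ne0$ in $F$ and $A$ is a pencil over $F$ of size at most $N$, then
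$$\operatorname{rank}A(T^{(d)}(\tau))=d\,\rho(A)$$
for all $\tau\in\bar F$, with fewer than $D_d$ exceptions.

*Proof.* **Construction.** Let $q,w,y_1,y_2$ be commuting indeterminates, and put $a_i=1+q^i$. For every field $F$, these are distinct elements of $F(q)$ of $q$-adic valuation zero. Hence they satisfy the hypothesis of Theorem 2. Clear denominators by setting
$$B_i=\Bigl(\prod_{m=1}^{2d-1}(1-q^m)\Bigr)H_i^{(d)}\in M_d(\mathbb Z[q]).$$
The entries have degree at most $(d+n)(2d-1)<4d^2$.

Let $C=\operatorname{diag}(1,w,\dots,w^{d-1})$, and let $P$ be the cyclic shift $e_j\mapsto e_{j+1\bmod d}$. Define
$$\widetilde B_i=\sum_{\alpha,\beta=0}^{d-1}\operatorname{tr}\!\bigl(B_iP^{-\beta}C^{d-\alpha}\bigr)\,(y_1C)^\alpha(y_2P)^\beta .$$
Its entries lie in $\mathbb Z[q,w,y_1,y_2]$. They have degree less than $4d^2$ in each variable and coefficients of $O(d)$ bits.

With $\Lambda=4d^3N$, define $T^{(d)}(t)$ from $\widetilde B$ by the substitution
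$$(q,w,y_1,y_2)=(t,\ t^{\Lambda},\ t^{\Lambda^2},\ t^{\Lambda^3}).\tag{6}$$
All of this takes polynomial time.

Now let $r=\rho(A)$, which we may assume is positive. Choose a primitive $d$-th root of unity $\omega\in\bar F$ and put $K=F(\omega)(q)$. Let $\kappa$ be the rank of $A(\widetilde B)|_{w=\omega}$ over $K(y_1,y_2)$.

**The rank $\kappa$ exceeds $d(r-1)$.** At $w=\omega$ we have $C^d=I$. For exponents in $[0,d-1]$,
$$\operatorname{tr}\bigl(C^{\alpha'}P^{\beta'}P^{-\beta}C^{d-\alpha}\bigr)=d\,\delta_{\alpha\alpha'}\delta_{\beta\beta'}.$$
So the $d^2$ matrices $C^\alpha P^\beta$ form a basis of $M_d(K)$, and $\widetilde B_i$ specializes to $dB_i$ at $y_1=y_2=1$. Specialization cannot increase rank. Lemma 5 and Theorem 2 over $F(q)$ therefore give
$$\kappa\ge\operatorname{rank}A(H^{(d)})\ge dr-(n-1)r^2>d(r-1).$$

**The rank $\kappa$ is a multiple of $d$.** Still at $w=\omega$, put $Y_1=y_1C$ and $Y_2=y_2P$. Then
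$$Y_1Y_2=\omega Y_2Y_1,\qquad Y_1^d=y_1^dI,\qquad Y_2^d=y_2^dI.$$
The $K$-algebra they generate has basis $Y_1^\alpha Y_2^\beta$, for $\alpha,\beta\ge0$. Comparing lexicographically leading terms shows that it has no zero divisors.

Invert the nonzero elements of its central subring $K[y_1^d,y_2^d]$. The resulting ring $\mathcal D\subseteq M_d(K(y_1,y_2))$ has no zero divisors and is finite-dimensional over the field $K(y_1^d,y_2^d)$. Hence it is a division ring.

Every $d\times d$ block of $A(\widetilde B)|_{w=\omega}$ lies in $\mathcal D$. Invertible row and column operations over $\mathcal D$ bring this matrix to the form $\operatorname{diag}(I_d,\dots,I_d,0,\dots,0)$. So $d$ divides $\kappa$.

**Conclusion.** It follows that $\kappa\ge dr$. Hence some $dr\times dr$ minor of $A(\widetilde B)$ is a nonzero element of $F[q,w,y_1,y_2]$. Its degree in each variable is less than $dN\cdot4d^2=\Lambda$.

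Substitution (6) sends its distinct monomials to distinct powers of $t$. The result is a nonzero polynomial of degree less than $\Lambda^4=D_d$. Away from its roots the rank is at least $dr$, and (1) gives equality. ∎

*Proof of Theorem 1.* In characteristic zero, take $d=nN^2$ and the tuples $T^{(d)}(\tau)$ for $\tau=1,\dots,D_d$.

To cover all fields with one list, we substitute matrices for $t$. For a prime $\ell$, let $\Gamma_\ell$ be the companion matrix of $1+t+\dots+t^{\ell-1}$. Let $\mathcal H(n,N)$ consist of the tuples
$$T^{(d)}(\Gamma_\ell)\in M_{d(\ell-1)}(\mathbb Z)^n,$$
where $d\in\{nN^2,\ nN^2+1\}$ and $\ell$ runs over the first $D_d$ primes. These primes are $O(D_d\log D_d)$, and all powers of $\Gamma_\ell$ have entries in $\{0,\pm1\}$. So the list is computable in polynomial time.

Fix $F$ and $A$, and choose one of the two values of $d$ that is nonzero in $F$. For distinct primes $\ell,\ell'$, the matrices $\Gamma_\ell$ and $\Gamma_{\ell'}$ have no common eigenvalue in $\bar F$. Indeed, a common eigenvalue $\zeta$ would satisfy $\zeta^\ell=\zeta^{\ell'}=1$. Then $\zeta=1$, which forces both $\ell$ and $\ell'$ to vanish in $F$, and that is impossible.

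Hence, for some listed $\ell$, no eigenvalue of $\Gamma_\ell$ is an exception in Proposition 9. Triangularize $\Gamma_\ell$ over $\bar F$. Then $A(T^{(d)}(\Gamma_\ell))$ becomes block triangular, with $\ell-1$ diagonal blocks, each of rank $d\rho(A)$. Its rank is at least $d(\ell-1)\rho(A)$, and (1) gives equality. ∎

## 5. Rational identities: proof of Corollary 3

A rational formula is a tree whose leaves are variables or constants and whose other nodes are sums, products or inverses. We use the standard linearization [Cohn, HW].

To each node we attach an affine pencil $L$, a constant row $b$ and a constant column $c$. They have the following property in any $F$-algebra: wherever the node is defined, $L$ is invertible and the node has value $bL^{-1}c$. Subscripts below refer to the children of the node.

* **Leaf $\xi$:** $L=\begin{pmatrix}1&-\xi\\0&1\end{pmatrix}$, $b=(1,0)$, $c=\binom01$.
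* **Sum:** $L=L_1\oplus L_2$, $b=(b_1,b_2)$, $c=\binom{c_1}{c_2}$.
* **Product:** $L=\begin{pmatrix}L_1&-c_1b_2\\0&L_2\end{pmatrix}$, $b=(b_1,0)$, $c=\binom0{c_2}$.
* **Inverse:** $L=\begin{pmatrix}L_1&c_1\\b_1&0\end{pmatrix}$, $b=(0,-1)$, $c=\binom01$.

In the last case, wherever the child is defined, the Schur complement shows that $L$ is invertible exactly when the child's value is invertible.

Let $\Phi$ be a formula as in the corollary. Take the direct sum of the $1\times1$ matrix $(1)$ and the pencils of all nodes of $\Phi^{-1}$. It has size at most $N=2(s+1)^2+1$. It is invertible over the free skew field, so it is full.

Homogenize this pencil with a new variable $x_0$. It stays full, since setting $x_0=1$ in a factorization would factor the original. By Theorem 1, it is invertible at some $(T_0,\dots,T_n)\in\mathcal H(n+1,N)$.

The $1\times1$ block shows that $T_0$ is invertible. So all the node pencils are invertible at
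$$T'=(T_0^{-1}T_1,\dots,T_0^{-1}T_n).$$
By induction from the leaves, every node of $\Phi^{-1}$ is defined at $T'$. Thus $\Phi(T')$ is defined and invertible. We let $\mathcal R(n,s)$ consist of the tuples $T'$ arising from all members of $\mathcal H(n+1,N)$ whose $T_0$ is invertible over the prime field.

A branching program on $s$ vertices computes $b(I-M)^{-1}c$, where $M$ is a strictly upper triangular $s\times s$ affine pencil. Apply the same argument to $(1)\oplus\begin{pmatrix}I-M&c\\b&0\end{pmatrix}$. ∎

## 6. Separating invariants: proof of Corollary 4

The reductions in this section follow ideas of [FS2] and [DM2]. The new input is the polynomial-size hitting sets. We use the standard fact that determinants and coefficients of characteristic polynomials have explicit polynomial-size commutative branching programs over $\mathbb Z$ (Berkowitz; Mahajan–Vinay).

### Conjugation

For a word $\pi$ in the variables, let $X_\pi$ be the corresponding product of members of a tuple $X$. For $T\in\mathcal R(n,8N^4+2)$, $1\le l<2N^2$ and matrix indices $j,k$, put
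$$g_{T,l,j,k}(X)=\sum_{|\pi|=l}(T_\pi)_{jk}X_\pi .$$
This is a block of $(\sum_iT_i\otimes X_i)^l$. Our invariants are the non-leading coefficients of the characteristic polynomials of these matrices. They are homogeneous, polynomially many, and have explicit polynomial-size branching programs.

Suppose they agree on $X$ and $Y$. Put $Z=X\oplus Y$, and let $\mathcal A$ be the unital algebra generated by $Z$. Since $\dim\mathcal A\le2N^2$, it is spanned by words of length less than $2N^2$.

We claim that $I$ and the matrices $g_{T,l,j,k}(Z)$ span $\mathcal A$. Let $\lambda$ be a linear functional on $M_{2N}(F)$ that kills them all. For $1\le l<2N^2$, the polynomial
$$\sum_{|\pi|=l}\lambda(Z_\pi)\,\pi$$
has a branching program consisting of a source, a sink, and $l+1$ layers indexed by the $4N^2$ matrix units. This is at most $8N^4+2$ vertices. The polynomial vanishes at every listed $T$, so it is zero by Corollary 3. Hence $\lambda$ kills $\mathcal A$, which proves the claim.

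We finish with the Brauer–Nesbitt argument. Let $V_1,\dots,V_h$ be the simple $\mathcal A$-modules. Let $m_j$ be the multiplicity of $V_j$ as a composition factor of $X$, minus its multiplicity in $Y$. For every $g$ in our spanning set,
$$\prod_j\det(t-g|_{V_j})^{m_j}=1.$$

Suppose some $m_j$ is nonzero, and divide all the $m_j$ by their greatest common divisor. The identity persists, because a quotient of monic polynomials that is a root of unity equals $1$.

Expanding at $t=\infty$ gives $\sum_jm_j\operatorname{tr}(g|_{V_j})=0$. By linearity this holds for all $g\in\mathcal A$. Since $\mathcal A$ maps onto $\prod_j\operatorname{End}_F(V_j)$, every $m_j$ vanishes in $F$. This contradicts $\gcd(m_j)=1$.

So $X$ and $Y$ have isomorphic semisimplifications. The orbit closure of a tuple contains its semisimplification, so all invariants agree on $X$ and $Y$.

### Left and right multiplication

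The invariants of positive degree are spanned by the functions $A\mapsto\det A(Z)$, where $Z$ ranges over square tuples of all sizes (Derksen–Weyman; Domokos–Zubkov).

Choose coprime $d,d'\ge nN^2$, both nonzero in $F$. Two of the numbers $2nN^2-1$, $2nN^2$, $2nN^2+1$ will do. Evaluate $T^{(d)}$ and $T^{(d')}$ at $\max(D_d,D_{d'})$ distinct scalars. If the prime field is too small, take the scalars from an extension with polynomially many elements, found by exhaustive search.

For each resulting tuple $T$, form the tuple $X^T(A)$ with members
$$X^T_{ijk}(A)=\operatorname{adj}(A(T))\,(A_i\otimes E_{jk}),$$
where the $E_{jk}$ are matrix units. The group acts on $X^T(A)$ by simultaneous conjugation. Our invariants are the functions $\det A(T)$, together with the separating conjugation invariants above evaluated at $X^T(A)$. They are homogeneous and have explicit polynomial-size branching programs.

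Suppose they agree on $A$ and $A'$. If all the $\det A(T)$ vanish, then neither pencil is full, by Proposition 9. By (1), $\det A(Z)=\det A'(Z)=0$ for all $Z$.

Otherwise $A$ is full. Choose listed tuples $T$ and $T'$, of sizes $d$ and $d'$, at which it is invertible. Put $\delta=\det A(T)=\det A'(T)$. Any tuple $Z$ of size $dc$ can be written as $Z_i=T_i\otimes I_c+\sum_{j,k}E_{jk}\otimes Z_{ijk}$. Then
$$\det A(Z)=\delta^c\det\Bigl(I+\delta^{-1}\sum_{i,j,k}X^T_{ijk}(A)\otimes Z_{ijk}\Bigr).$$
For fixed $\delta$ and $Z$, the right side is a conjugation invariant of $X^T(A)$. Hence $\det A(Z)=\det A'(Z)$.

For $Z$ of arbitrary size, take its direct sum with copies of $T'$ until the size is divisible by $d$. Then cancel the nonzero factors $\det A(T')=\det A'(T')$. Thus all invariants agree on $A$ and $A'$.

### Finiteness

For either action, comparing a point with $0$ shows that our invariants cut out the null cone. Hilbert's criterion, valid for reductive groups in every characteristic, says that the invariant ring is finite over the subalgebra generated by any homogeneous invariants that cut out the null cone. ∎

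## 7. Scope

The exponents in Theorem 1 are large, and I have not optimized them. The evaluation points are matrices, so the results do not give scalar hitting sets for commutative determinants or for read-once branching programs.
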